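\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\newcommand{\Pf}{\noindent{\it Proof}}
\newcommand{\ed}{\qed\vspace{3mm}}
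\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Minimal representation of $D_4$: quartic base change and automorphic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that base change for $\GL_2$ and $\GL_3$, as well as automorphic induction of Hecke characters, exist for every extension of number fields of degree four, including those whose Galois closure has group $A_4$ or $S_4$. As a consequence, all monomial four-dimensional Artin representations are automorphic. The first part is local: we write the minimal representation of $D_4$ in a polarization attached to a quartic field and identify the spherical vector with a Kloosterman sum. In the second part the automorphic functional converts this formula into an identity between Whittaker coefficients on $\SL_2$ over the two fields.
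\end{abstract}

\maketitle

\centerline{\sc Introduction}

\bigskip

Let $L/F$ be a finite extension of number fields. Functoriality predicts that automorphic representations of $\GL_n$ over $F$ lift to $L$ (base change), and that Hecke characters of $L$ give automorphic representations of $\GL_{[L:F]}$ over $F$ (automorphic induction). For cyclic extensions this was established in \cite{L} and \cite{AC}. For non-normal cubic extensions, Jacquet, Piatetski-Shapiro and Shalika constructed the induction of characters \cite{JPSS1} and base change for $\GL_2$ \cite{JPSS2}. The next case is that of a quartic extension without a quadratic subfield, so that the Galois closure $\wt L$ has group $A_4$ or $S_4$. As far as we know, it has been treated only under additional hypotheses. Results based on Galois representations, such as \cite{Di} and \cite{Ha}, require algebraic representations and totally real or CM fields. Particular families of Artin representations were handled in \cite{R2} and \cite{Ma}.

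In this paper we settle the quartic case. For every extension $L/F$ of degree $4$ we prove that each cuspidal representation of $\GL_2(\A_F)$ or $\GL_3(\A_F)$ has a base change to $L$ (Theorems \ref{mainthm} and \ref{gl3thm}), and that each Hecke character of $L$ has an automorphic induction to $\GL_4(\A_F)$ (Theorem \ref{indthm}). These liftings agree with the local Langlands correspondence at all places, and nothing is assumed about archimedean components. In particular, Maass forms are included. It follows that the strong Artin conjecture holds for all monomial representations of dimension four.

Everything rests on the case of $\GL_2$ and $\Gal(\wt L/F)=A_4$. Here a cuspidal representation $\pi$ can be lifted to $\wt L$ and then descended to a representation $\Pi$ over $L$. However, if the Frobenius at $v$ is a $3$-cycle and $w|v$ is the place of degree one, this only shows that the Satake parameters of $\Pi_w$ and $\pi_v$ have the same cube. These places have density $2/3$, and the problem is to extract the cube root.

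Our tool is the description of minimal representations by Kazhdan and Polishchuk \cite{KP}. They work in a space of functions $f(y,x_0,x)$ and compute the spherical vector, whose essential factor is $\psi(I(x)/x_0y)$ for a cubic form $I$. They also show that the automorphic functional is the sum of $f$ over rational points, plus terms attached to $y=0$. Thus a formula for the spherical vector is a formula for Fourier coefficients of an automorphic form. We apply this idea to a subgroup of $D_4$. The four ends of the extended Dynkin diagram give a homomorphism from $\SL_2^4$, and they can be permuted by $S_4$. Accordingly, $\Res_{L/F}\SL_2$ maps to the quasi-split group of type $D_4$ attached to the cubic resolvent of $L$. Its unipotent subgroup gives a new polarization of the Heisenberg group, in which the minimal representation consists of functions $f^L(y,\xi)$ with $\xi\in L$. Our main local result (Theorem \ref{sphthm}) says that for suitable $\xi$ the spherical vector is a Kloosterman sum:
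$$f_0^L(y,\xi)=|y|^{\frac12}\Kl(\kappa\Nm_{L/F}\xi;\,y),$$
where $\kappa\in F^*$ is a constant. After summation over $y\in F^*$, the left-hand side becomes a Whittaker coefficient of an automorphic function on $\SL_2$ over $L$. The right-hand side becomes a Whittaker coefficient of a Poincar\'e series on $\SL_2$ over $F$. Hecke operators then isolate $\pi$ on one side and $\Pi$ on the other.

The comparison of Kloosterman sums as a route to base change goes back to Zagier \cite{Z} and Ye \cite{Y} in the quadratic case. The closest earlier work is that of Mao and Rallis \cite{MR}, who obtained cubic base change by comparing the Kuznetsov formula with a formula involving a theta function. The minimal representation of $D_4$ enters another comparison of this kind in \cite{FO}. Our preliminary reductions follow Langlands \cite{L} and Tunnell \cite{T}, and the use of converse theorems in the last section follows \cite{JPSS1} and \cite{JPSS2}. The method gives nothing in degree five.

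Here is the plan. Part I consists of section \ref{modelsec}, where the new polarization is constructed, and section \ref{sphsec}, where the spherical vector is computed. Part II begins with the statement of the main theorem and its reduction to $A_4$ in section \ref{redsec}. Section \ref{idsec} contains the global identity, and section \ref{proofsec} completes the proof. Automorphic induction and the case of $\GL_3$ are deduced in section \ref{indsec}.

\bigskip

\centerline{\bf Part I. Local results}

\section{The minimal representation and quartic fields}\label{modelsec}

In this part $L/F$ is a quartic extension of number fields with $\Gal(\wt L/F)=A_4$, and $E\subset\wt L$ is the cyclic cubic extension of $F$. We fix a non-trivial character $\psi$ of $\A/F$, where $\A=\A_F$, and use self-dual measures. The symbols $\Nm$ and $\Tr$ denote norm and trace down to $F$ or $F_v$. In $\SL_2$ we put
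$$n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad m(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
For $a\in F_v^*$ let $\gamma(a)=|2a|^{1/2}\int\psi(ax^2)dx$ be the Weil index \cite{W}. It depends only on $a$ modulo squares, satisfies $\gamma(-a)=\gamma(a)^{-1}$, and its product over all places is $1$ for $a\in F^*$.

\subsection{The standard realization}\label{stdsec}

Let $G$ be the simply connected quasi-split group of type $D_4$ attached to $E$. Let $P=MH$ be its Heisenberg parabolic subgroup, and let $Z=\{z(u)\}$ be the center of $H$. The Levi subgroup $M$ acts on $Z$ by a character $\omega$ with kernel $M_1=\Res_{E/F}\SL_2$. The $M$-stable complement to $\operatorname{Lie}Z$ in $\operatorname{Lie}H$ is
$$V=F\oplus E\oplus E\oplus F\ni\ba=(a_0,a,b,b_0),$$
and we write $e(\ba)=\exp(\ba)\in H$. Over $\overline F$ the $M_1$-module $V$ is the tensor product of three standard representations of $\SL_2$. The tensor product of the columns $(z_i,u_i)^t$ has coordinates
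$$a_0=u_1u_2u_3,\qquad a_i=z_iu_ju_k,\qquad b_i=u_iz_jz_k,\qquad b_0=z_1z_2z_3,$$
where $\{i,j,k\}=\{1,2,3\}$. The symplectic form is $\langle\ba,\ba'\rangle=\Tr(ba'-b'a)-b_0a_0'+b_0'a_0$. The relative root system of $G$ is of type $G_2$. Its long simple root $\beta_0$ corresponds to the coordinate $a_0$, and its short simple root $\alpha$ to the subgroup $\{n(t)\}\subset M_1$.

For a place $v$ and $y\in F_v^*$ define operators on Schwartz functions of $\bx=(x_0,x)\in F_v\oplus E_v$ by
$$\rho_y(\ba)\phi(x_0,x)=\psi\Big(\frac{\Tr(b(x-a/2))-b_0(x_0-a_0/2)}{y}\Big)\phi(x_0-a_0,x-a).$$
At a finite place of odd residue characteristic, the minimal representation of $G(F_v)$ was constructed by Kazhdan \cite{K}; see also \cite[\S1.1]{KP} and \cite{GS}. Its space of smooth vectors $R_v$ consists of functions $f(y,x_0,x)$, $y\in F_v^*$, which are Schwartz functions of $\bx$ for each $y$. With a suitable choice of signs of the coordinates, one has
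\begin{equation}\label{Heq}
z(u)f=\psi(uy)f,\qquad (e(\ba)f)(y,\cdot)=\rho_y(y\ba)f(y,\cdot),
\end{equation}
$$\beta_0^\vee(t)f=f(ty,t^{-1}x_0,x),\qquad Af=\psi\Big(\frac{\Nm x}{x_0y}\Big)f(-x_0,y,x),$$
where $A$ represents the reflection in $\beta_0$. The group $M_1(F_v)$ acts for each $y$ by the Weil representation:
\begin{align*}
n(t)f&=\psi\Big(\frac{\Nm(x)-\Nm(x-x_0t)}{x_0y}\Big)f(y,x_0,x-x_0t),\\
m(t)f&=|\Nm t|\,f(y,\Nm(t)x_0,\Nm(t)t^{-2}x),\\
Jf&=|y|^{-2}\int f(y,x_0',x')\,\psi\Big(\frac{x_0x_0'+\Tr(xx')}{y}\Big)dx_0'dx'.
\end{align*}
No Weil index occurs here: the quadratic form $(\Nm(x+x_0)-\Nm x)/x_0$ becomes hyperbolic over the cubic extension $E$, hence is hyperbolic. Put $\Lambda=\{\ba: a_0=a=0\}$. We will use three further known facts.

\smallskip
\noindent(R1) Up to a scalar, $f\mapsto f(1,0,0)$ is the only functional on $R_v$ on which $Z\cdot e(\Lambda)$ acts by the character $z(u)e(\ba)\mapsto\psi(u)$ (see \cite{K}, \cite{GS}, \cite[\S6.2]{KP}).

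\noindent(R2) If $E_v$ is split and $R_v$ has a non-zero functional on which $H(F_v)$ acts by $e(\ba)\mapsto\psi(\langle\ba,\ba'\rangle)$, then $\ba'$ is zero or a pure tensor (see \cite[\S3.2]{KP}).

\noindent(R3) There is an irreducible automorphic representation of $G(\A)$ whose component at almost every place is $R_v$ (see \cite{K}, \cite{GGJ}). We denote by $\RR$ its space of smooth automorphic forms.
\smallskip

Let $v\nmid6$ be unramified in $E$, with $\psi_v$ of order $0$. Write $\OO$ and $\OO_E$ for the rings of integers of $F_v$ and $E_v$. Suppose that $R_v$ has a $G(\OO)$-invariant vector $f_0$ with $f_0(1,0,0)=1$. We need only part of the formula for $f_0$ obtained in \cite{KP} for split groups, and this part is easy to prove for any $E_v$.

\begin{lem}\label{f0lem}
(a) The function $f_0$ is supported on integral $(y,x_0,x)$, and depends only on $\bx$ modulo $y$. If $y$ is a unit, then $f_0=1$ for all integral $\bx$.

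\noindent(b) If $y\in\OO$, $x_0\in\OO^*$ and $x\in\OO_E$, then $f_0=\psi(\Nm(x)/x_0y)$.

\noindent(c) If $x\in\OO_E^*$ and neither $y$ nor $x_0$ is a unit, then $f_0=0$.
\end{lem}

\Pf. Part (a) expresses the invariance under $H(\OO)$ and $\beta_0^\vee(\OO^*)$. Part (b) follows from (a) and $Af_0=f_0$. In (c) we may assume $|x_0|\le|y|<1$ by applying $A$, and then $x_0=0$ by (a). At such a point $n(t)$ acts by $\psi(\Tr(t\Nm(x)/x)/y)$, which is a non-trivial character of $t\in\OO_E$.
\ed

\subsection{The polarization attached to $L$}\label{polsec}

Choose a generator of $L$ of trace zero, with conjugates $\vartheta_0,\ldots,\vartheta_3$. As in Euler's solution of the quartic, put $s_i=(\vartheta_0+\vartheta_i)/2$ for $i=1,2,3$. The numbers $\delta_i=s_i^2$ are the conjugates of an element $\delta\in E^*$, and $\nu=s_1s_2s_3$ lies in $F^*$. Call $\eps\in\{\pm1\}^3$ {\it even} if $\eps_1\eps_2\eps_3=1$, and {\it odd} otherwise. The $\vartheta_j$ are the sums $\sum\eps_is_i$ with $\eps$ even. We set
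$$\kappa=(8\nu)^{-2}.$$

Let $\xi_\eps$ be the linear form on $V\otimes\overline F$ that equals $\prod(z_i+\eps_is_iu_i)$ on pure tensors. For even $\eps$ we have
$$\xi_\eps=(b_0+\nu a_0)+\sum_i\eps_is_i\,(b_i+\nu a_i/\delta_i),$$
and for odd $\eps$ the same formula holds with $-\nu$ in place of $\nu$. The Galois group permutes the four even forms as it permutes the $\vartheta_j$. Hence they are the conjugates of an $F$-linear map $V\to L$. The common kernels of the even and of the odd forms are the complementary Lagrangian subspaces
$$\fn=\{b_0=-\nu a_0,\ b=-\nu a/\delta\},\qquad \fn'=\{b_0=\nu a_0,\ b=\nu a/\delta\}.$$
For $\xi\in L$ let $\wt\xi\in\fn'$ be the vector mapping to $\xi$. We identify $\fn$ with $L$ so that $\langle u,\wt\xi\rangle=\Tr(u\xi)$.

\begin{lem}\label{iotalem}
There is a homomorphism $\iota:\Res_{L/F}\SL_2\to G$ such that $\iota(n(u))=e(u)$ for $u\in L=\fn$, $\iota(m(t))\in M$, and $\omega(\iota(m(t)))=\Nm t$. For $t\in F^*$ one has $\iota(m(t))=\omega^\vee(t^2)$.
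\end{lem}

\Pf. Let $T\subset M$ be the maximal torus generated by the center of $M$ and by the torus of $M_1$ that preserves the lines $z_i\pm s_iu_i=0$. It is defined over $F$. Its root lines in $V$ are the coordinate axes for the eight forms $\xi_\eps$. The corresponding roots are $\frac12(\omega\pm\alpha_1\pm\alpha_2\pm\alpha_3)$, where $\pm\alpha_i$ are the roots of $M_1$, and $\omega,\alpha_1,\alpha_2,\alpha_3$ are mutually orthogonal. Thus the four roots occurring in $\fn$ are mutually orthogonal, have sum $2\omega$, and each has pairing $1$ with $\omega$. Together with their negatives they generate an $F$-subgroup of type $A_1^4$. It has a Borel subgroup over $F$ with unipotent radical $e(\fn)$, and its simple factors are permuted like the embeddings of $L$. So its simply connected cover is $\Res_{L/F}\SL_2$. Conjugating by a diagonal element of $\GL_2(L)$, we obtain the chosen identification of $\fn$ with $L$.
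\ed

Let $v$ be any place. Put $q(\bx)=\frac\nu2(\Tr(x^2/\delta)-x_0^2)$. Substitution in the formula for $\rho_y$ shows that the functional
$$\lambda_y(\phi)=\gamma(2\nu y)^{-1}|y|^{-2}\int\phi(\bx)\,\psi(q(\bx)/y)\,d\bx$$
is invariant under $\rho_y(\fn)$. For a function $f(y,\bx)$ and $\xi\in L_v$ we define
\begin{equation}\label{fLeq}
f^L(y,\xi)=\lambda_y\big(\rho_y(-\wt\xi)f(y,\cdot)\big).
\end{equation}
For fixed $y$ this is a Fourier transform composed with multiplications by quadratic characters, so it is an isomorphism onto $\Sch(L_v)$. By (\ref{Heq}), the element $\iota(n(u))$ multiplies $f^L$ by $\psi(\Tr u\xi)$.

\section{The spherical vector in the new polarization}\label{sphsec}

\subsection{Kloosterman sums}

We call a finite place $v$ {\it good} if the assumptions of Lemma \ref{f0lem} hold, $v$ is unramified in $\wt L$, the elements $\nu$ and $\delta$ are units, $\RR$ has component $R_v$, and $\iota$ maps integral points to $G(\OO)$. We will see in \S\ref{fouriersec} that almost all places are good. For $a,y\in\OO$ with $y\ne0$ put
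$$\Kl(a;y)=\sum_{\tau\in(\OO/y\OO)^*}\psi\Big(\frac{\tau+a\tau^{-1}}{y}\Big).$$
This equals $1$ when $y$ is a unit. We set $\Kl(a;y)=0$ if $a$ or $y$ is not integral.

\begin{thm}\label{sphthm}
Let $v$ be a good place.

\noindent(i) If $\xi\in L_v$ is a unit, then $f_0^L(y,\xi)=|y|^{\frac12}\Kl(\kappa\Nm\xi;y)$.

\noindent(ii) Let $w|v$ be a place of $L$ with $L_w=F_v$, and let $\xi\in L_v^*$ be a unit at the other places above $v$. Then for $t\in L_w^*$ one has
$$(\iota(m(t))f_0)^L(y,\xi)=|t|^2|y|^{\frac12}\Kl(\kappa t^2\Nm\xi;\,ty).$$
\end{thm}

The proof occupies the next two subsections. In both we move $\fn$ to a simpler position by an element of $M_1(\OO)$. A functional on $\Sch(F_v\oplus E_v)$ invariant under $\rho_y$ of a given Lagrangian subspace is unique up to a scalar. To find the scalar we evaluate on the function $\Delta$, the characteristic function of a very small ball around $0$ divided by its volume. Note that $\Delta$ is fixed by $n(t)$ for integral $t$, and that
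\begin{equation}\label{Deltaeq}
\lambda_y(\Delta)=\gamma(2\nu y)^{-1}|y|^{-2}.
\end{equation}
For a unit $s$ we use the matrix
$$k(s)=\begin{pmatrix}1&s\\-1/2s&1/2\end{pmatrix}=n(-2s)\,m(-2s)\,J\,n(-s).$$
It takes the column $(z,u)^t$ to $(z+su,\,-(z-su)/2s)^t$.

\subsection{Places with a factor of degree one}

Let $w$ be as in (ii). After renumbering the $\vartheta_j$, we may assume that $w$ corresponds to $\eps=(1,1,1)$. Then $s=(s_i)$ is an element of $\OO_E^*$ with $\Nm s=\nu$. Put $k=k(s)\in M_1(\OO)$. From the definition of the forms $\xi_\eps$ we get
$$k\fn=\{a=b_0=0\},\qquad k\wt\xi=(0,c,0,\xi_w).$$
Here $c_i=\xi_\eps/4s_js_k$, for the even $\eps$ whose only sign $+$ is in position $i$. Thus $c$ is a unit and $\xi_w\Nm c=\kappa\Nm\xi$.

The functional $\lambda'(\phi)=|y|^{-1/2}\int\phi(x_0,0)dx_0$ is invariant under $\rho_y(k\fn)$, so $\lambda'\circ k$ is proportional to $\lambda_y$. The function $J\Delta$ equals $|y|^{-2}$ on a very large ball and vanishes elsewhere. Hence on this ball $k\Delta(x_0,0)=|y|^{-2}\psi(-8\nu x_0^2/y)$, and
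$$\lambda'(k\Delta)=|y|^{-2}\gamma(-8\nu/y)=\lambda_y(\Delta).$$
Therefore $\lambda_y=\lambda'\circ k$, and (\ref{fLeq}) becomes
\begin{equation}\label{case1eq}
f^L(y,\xi)=|y|^{-\frac12}\int(kf)(y,x_0,c)\,\psi(\xi_wx_0/y)\,dx_0
\end{equation}
for all $f\in R_v$.

Take $f=f_0=kf_0$. By Lemma \ref{f0lem}(a), the integral vanishes unless $y$ and $\xi_w$ are integral, and it equals $1$ if in addition $y$ is a unit. If $|y|<1$ and $\xi_w$ is integral, parts (b) and (c) of the lemma give
$$f_0^L(y,\xi)=|y|^{-\frac12}\int_{\OO^*}\psi\Big(\frac{\Nm(c)x_0^{-1}+\xi_wx_0}{y}\Big)dx_0=|y|^{\frac12}\Kl(\kappa\Nm\xi;y).$$
Finally, $k$ conjugates $T$ to the standard torus and takes the root line $L_w\subset\fn$ to the line of $\beta_0$. So $k\,\iota(m(t))k^{-1}=\beta_0^\vee(t)$ for $t\in L_w^*$, and (\ref{case1eq}) gives
$$(\iota(m(t))f)^L(y,\xi)=|t|^{\frac32}f^L(ty,t^2\xi),$$
where $t$ multiplies only the component $\xi_w$. This proves (ii). It also proves (i) whenever the Frobenius at $v$ is trivial or a $3$-cycle.

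\subsection{The remaining places}

Suppose that the Frobenius is a product of two transpositions. Then $E_v=F_v^3$, and we may assume that $s_1$ and $d=s_2s_3$ lie in $F_v$, while $K=F_v(s_2)$ is the unramified quadratic extension. We have $L_v=K\times K$ and $\xi=(\xi_+,\xi_-)$, where $\xi_+$ corresponds to $\eps=(1,1,1)$ and $\xi_-$ to $\eps=(-1,1,-1)$.

As in \cite[\S2]{KP}, we pass to a model attached to a quadratic space. Put
$$\wt\phi(X)=|y|^{-\frac12}\int\phi(x_0,x_1,x_2,x_3)\,\psi(-px_1/y)\,dx_1,\qquad X=(x_0,x_2,x_3,p).$$
Let $Q(X)=x_0p-x_2x_3$, and let $B(X,Y)=Q(X+Y)-Q(X)-Q(Y)$. Write a vector of $V$ as a pair $(X',Y')$, with $X'=(a_0,a_2,a_3,b_1)$ and $Y'=(a_1,b_3,b_2,b_0)$. Then $\rho_y(X',0)$ is the translation $\wt\phi(X)\mapsto\wt\phi(X-X')$, and $\rho_y(0,Y')$ is multiplication by $\psi(-B(X,Y')/y)$. This is the usual model of the Weil representation for $\SL_2\times\mathrm O(Q)$. In the first factor of $M_1$, the element $n(t)$ multiplies by $\psi(-tQ/y)$, and $J$ is the unitary Fourier transform with respect to $\psi(B/y)$. The other two factors act by left and right multiplication on $X$, viewed as a $2\times2$ matrix.

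The function $\wt f_0$ vanishes unless $y$ and $X$ are integral. For $y\in\OO$ and primitive integral $X$ we have
\begin{equation}\label{coneeq}
\wt f_0(y,X)=\begin{cases}|y|^{-\frac12},&Q(X)\in y\OO,\\0,&\text{otherwise}.\end{cases}
\end{equation}
Indeed, this follows from Lemma \ref{f0lem}(b) if $x_0$ is a unit, and every primitive $X$ can be brought to this form by $\SL_2(\OO)\times\SL_2(\OO)$.

Introduce the $K$-valued coordinates $\zeta_\pm(X)=p\pm dx_0+s_2x_3\pm s_3x_2$. Then $4dQ=\Nm\zeta_+-\Nm\zeta_-$. Let $k$ be the element $k(s_1)$ of the first factor of $M_1(\OO)$. We have
$$k\fn=\{\zeta_-(X')=\zeta_+(Y')=0\}.$$
The vector $k\wt\xi=(X',Y')$ is determined by $\zeta_+(X')=\zeta_-(Y')=0$, $\zeta_-(X')=-\xi_-/2s_1$ and $\zeta_+(Y')=\xi_+$. The functional
$$\lambda''(\phi)=|y|^{-1}\int_{\zeta_-(X)=0}\wt\phi(X)\,dX$$
is invariant under $\rho_y(k\fn)$. Here the integral points of the plane $\zeta_-=0$ have volume $1$.

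On a very large ball, $\wt{k\Delta}$ equals $|y|^{-3/2}\psi(2s_1Q/y)$ times an approximate delta function in $x_0$. On the plane $\zeta_-=0$ we have $Q=dx_0^2-dx_2^2/\delta_2$. Since $s_1d=\nu$ and $\delta_2$ is a non-square unit,
$$\lambda''(k\Delta)=|y|^{-\frac52}\int\psi\Big(-\frac{2\nu x_2^2}{\delta_2y}\Big)dx_2=(-1)^{v(y)}\gamma(2\nu y)^{-1}|y|^{-2}.$$
Comparing with (\ref{Deltaeq}), we find $\lambda_y=(-1)^{v(y)}\lambda''\circ k$.

Now let $\xi$ be a unit and $y\in\OO$. Only primitive $X$ occur in (\ref{fLeq}), so (\ref{coneeq}) gives
$$f_0^L(y,\xi)=(-1)^{v(y)}|y|^{\frac12}\sum_{\zeta\in\OO_K/y,\ \Nm\zeta\equiv r}\psi\Big(\frac{\Tr(b\zeta)}y\Big),\qquad r=\frac{\Nm\xi_-}{4\delta_1},\quad b=\frac{\overline{\xi_+}}{4d}.$$
The last sum is evaluated as in \cite{Z}. It equals
$$|y|\sum_{\tau\in\OO/y}\ \sum_{\zeta\in\OO_K/y}\psi\Big(\frac{\tau(r-\Nm\zeta)+\Tr(b\zeta)}{y}\Big).$$
Since $b$ is a unit, the inner sum vanishes unless $\tau$ is invertible modulo $y$. For invertible $\tau$ it equals $(-1)^{v(y)}|y|^{-1}\psi((\tau r+\tau^{-1}\Nm b)/y)$. The two signs cancel, and $r\Nm b=\kappa\Nm\xi$. This completes the proof of Theorem \ref{sphthm}.
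\ed

\bigskip

\centerline{\bf Part II. Global picture}

\section{The main theorem and first reductions}\label{redsec}

\subsection{Statement}

Let $\tau$ be an isobaric automorphic representation of $\GL_n(\A_F)$, and let $F'/F$ be a finite extension. A {\it base change} $\tau_{F'}$ is an isobaric representation of $\GL_n(\A_{F'})$ whose Langlands parameter at {\it every} place is the restriction of that of $\tau$. We say that a cuspidal representation of $\GL_2$ is {\it of solvable type} if it corresponds to a representation of the global Weil group with solvable image.

\begin{thm}\label{mainthm}
Let $L/F$ be an extension of number fields of degree $4$. Then every cuspidal representation $\pi$ of $\GL_2(\A_F)$ has a base change $\pi_L$. It is cuspidal unless $\pi$ is of solvable type.
\end{thm}

We rely on the following results. The liftings in them are compatible at all places with the local Langlands correspondence \cite{HT}, \cite{He}.

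\smallskip
\noindent(B1) Base change and automorphic induction exist for cyclic extensions of prime degree. The base change of a cuspidal $\tau$ is cuspidal unless $\tau$ is fixed by a non-trivial character of the extension. Every Galois invariant cuspidal representation is a base change, unique up to twist by such characters \cite{L}, \cite{AC}.

\noindent(B2) Induction of characters and base change for $\GL_2$ exist for all cubic extensions \cite{JPSS1}, \cite{JPSS2}.

\noindent(B3) Two-dimensional representations of the Weil group with solvable image are automorphic \cite{JL}, \cite{L}, \cite{T}.

\noindent(B4) The adjoint lift $\Ad(\tau)$ from $\GL_2$ to $\GL_3$ exists. It is cuspidal if $\tau$ is cuspidal and not dihedral \cite{GJ}, and it determines a cuspidal $\tau$ up to twist \cite{R1}.

\noindent(B5) The local exponents of a unitary cuspidal representation of $\GL_2$ are at most $7/64$ in absolute value \cite{BB}.

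\subsection{Reduction to $A_4$}

If $\pi$ is of solvable type, the theorem follows from (B3). From now on $\pi$ is unitary and not of solvable type.

\begin{lem}\label{solvlem}
If $F'/F$ is a tower of cyclic extensions, then $\pi_{F'}$ is cuspidal and not of solvable type.
\end{lem}

\Pf. We may assume that $F'/F$ is cyclic of prime degree. Since $\pi$ is not dihedral, $\pi_{F'}$ is cuspidal. Suppose that it corresponds to a representation of $W_{F'}$ with solvable image. This representation is irreducible and Galois invariant, so it extends to $W_F$. The extension is automorphic by (B3), and it corresponds to a twist of $\pi$ by (B1). This is a contradiction.
\ed

In particular, the theorem holds if $L/F$ has an intermediate field.

\begin{lem}
It suffices to prove Theorem \ref{mainthm} when $\Gal(\wt L/F)=A_4$.
\end{lem}

\Pf. We follow \cite{T}. Suppose that the group is $S_4$. Let $K$ and $E$ be a quadratic and a cubic extension of $F$ inside $\wt L$. The extension $LK/K$ has group $A_4$, so $\pi_{LK}$ exists. It is invariant under $\Gal(LK/L)$, hence equals $\Pi_{LK}$ for a cuspidal $\Pi$ over $L$. The extension $LE/L$ is cubic and $LE/E$ is a tower of two quadratic extensions, so $\Pi_{LE}$ and $\pi_{LE}$ exist. They have the same cuspidal base change to the quadratic extension $\wt L=LEK$. After twisting $\Pi$ by the character of $LK/L$ if necessary, we get $\Pi_{LE}=\pi_{LE}$.

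Every element of $\Gal(\wt L/L)=S_3$ lies in $\Gal(\wt L/LK)$ or in a conjugate of $\Gal(\wt L/LE)$. Hence, at each place of $L$, the parameter of $\Pi$ and the restricted parameter of $\pi$ have the same character on the Weil group. Their monodromy operators vanish simultaneously, as one sees over $\wt L$. So the two parameters are isomorphic.
\ed

Until the end of section \ref{proofsec} we are in the setting of Part I. The cuspidal representation $\pi_{\wt L}$ is invariant under the cyclic group $\Gal(\wt L/L)$ of order $3$. Hence there is a cuspidal representation $\Pi$ of $\GL_2(\A_L)$ with
\begin{equation}\label{Pieq}
\Pi_{\wt L}=\pi_{\wt L},\qquad \omega_\Pi=\omega_\pi\circ\Nm_{L/F}.
\end{equation}
The condition on central characters is achieved by a cubic twist. We must show that $\Pi$ is a base change of $\pi$. At places of $L$ that split in $\wt L$ there is nothing to prove. Among the places unramified in $\wt L/F$, this leaves only those of degree one whose Frobenius is a $3$-cycle.

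\subsection{Multiplicity one}

A place of $F$ will be called {\it split} if it splits completely in $\wt L$.

\begin{lem}\label{multlem}
(a) Let $\tau$ be an isobaric representation of $\GL_2(\A_{\wt L})$ such that $\Ad(\tau)$ and $\Ad(\pi_{\wt L})$ agree at almost all places above split places. Then they are isomorphic. In particular, $\tau$ is cuspidal.

\noindent(b) Let $\tau$ be a cuspidal representation of $\GL_2$ over $F$ (resp., over $L$) whose adjoint lift agrees with that of $\pi$ (resp., $\Pi$) at almost all places above split places. Then $\tau$ is a twist of $\pi$ (resp., $\Pi$).
\end{lem}

\Pf. (a) By Lemma \ref{solvlem}, $\Ad(\pi_{\wt L})$ is cuspidal. The exponents of both adjoint lifts are at most $7/32$. This is (B5) if $\tau$ is cuspidal, and otherwise it follows from the agreement at one place. Almost all of the remaining places have degree at least $2$ over $F$. So their contribution to the Rankin--Selberg $L$-functions of the constituents converges absolutely for $\operatorname{Re}s>\frac12+\frac7{16}$. Hence the proof of strong multiplicity one in \cite{JS}, which looks at poles in $\operatorname{Re}s\ge1$, applies unchanged.

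(b) By (a), the two adjoint lifts become isomorphic over $\wt L$. We descend through cyclic steps of prime degree. At each step they differ by a character $\eta$ of the step. Central characters give $\eta^3=1$. Self-duality shows that twisting by $\eta^2$ fixes them, so $\eta^2=1$ because their base change is cuspidal. Thus $\eta=1$, and we conclude by (B4).
\ed

\section{The automorphic functional and Poincar\'e series}\label{idsec}

For a function $\theta$ on $\SL_2(L)\backslash\SL_2(\A_L)$ and $\xi\in L$ we write
$$\theta^\xi(g)=\int_{L\backslash\A_L}\theta(n(u)g)\,\psi(-\Tr u\xi)\,du,$$
and similarly over $F$.

\subsection{Fourier coefficients}\label{fouriersec}

For $\Theta\in\RR$ let $\ell(\Theta)$ be the Fourier coefficient of $\Theta$ at $1$ along $Z\cdot e(\Lambda)$, for the character in (R1). The group $P(F)$ acts transitively on the automorphic characters of $Z\cdot e(\Lambda)$ that are non-trivial on $Z$. Since $Z(\A)$ does not act trivially on $\RR$, we have $\ell\ne0$. By (R1), at almost all places the spherical vector does not vanish at $(1,0,0)$. So almost all places are good.

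Fix a finite set $S$ of places such that all $v\notin S$ are good, $\pi$ and $\Pi$ are unramified outside $S$, and $\ell$ is non-zero on some form that is spherical outside $S$. We write $F_S=\prod_{v\in S}F_v$, and $\A^S$ for the adeles outside $S$.

\begin{prop}\label{thetaprop}
For every $\Phi\in C_c^\infty(F_S^*\times L_S)$ there is $\Theta\in\RR$, spherical outside $S$, such that the function $\theta=\Theta\circ\iota$ satisfies
$$\theta^\xi(g)=\sum_{y\in F^*}\Phi(y,\xi)\prod_{v\notin S}(\iota(g_v)f_{0,v})^L(y,\xi)$$
for all $\xi\in L$ and $g\in\SL_2(L\otimes\A^S)$.
\end{prop}

\Pf. For $y\in\A^*$ and $\bx\in\A\oplus\A_E$, viewed as the vector $(x_0,x,0,0)$, put
$$f_\Theta(y,\bx)=\ell\big(\beta_0^\vee(y)\,e(-\bx/y)\,\Theta\big).$$
The same expression recovers $f(y,\bx)$ from $f\mapsto f(1,0,0)$ in the local model. So $H(\A)$ acts on the functions $f_\Theta$ by (\ref{Heq}), at all places. By (R1), if $\Theta=\Theta_S\otimes\bigotimes_{v\notin S}f_v$, then $f_\Theta=f_S\prod_{v\notin S}f_v$ for a smooth function $f_S$ depending only on $\Theta_S$. Fourier expansion along $Z\cdot e(\Lambda)$ gives
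\begin{equation}\label{functeq}
\Theta(1)=\sum_{y\in F^*}\ \sum_{\bx\in F\oplus E}f_\Theta(y,\bx)+\Theta_Z(1),
\end{equation}
where $\Theta_Z$ is the constant term along $Z$. The double sum is the leading term of the automorphic functional of \cite[\S8]{KP}. The inner sum is a theta function on $H(\A)$, and $f_\Theta(y,\cdot)$ is a Schwartz function.

The space $\fn$ projects isomorphically onto the space of $\bx$. So the integral of this theta function over $e(\fn)$ unfolds to $\int f_\Theta(y,\bx)\psi(q(\bx)/y)d\bx$. By the product formulas for $|y|$ and $\gamma$, this is the adelic functional $\lambda_y$. Translating by the rational element $e(-\wt\xi/y)$, we see that the $\xi$-th coefficient of the double sum in (\ref{functeq}) is $\sum_yf_\Theta^L(y,\xi)$.

It remains to choose $\Theta_S$ so that $f_S^L=\Phi$ and $\Theta_Z$ vanishes on $G(\A^S)$. Let $f$ be the function with $f^L=\Phi$. By a partition of unity, we may assume that it is supported in a small neighborhood of one value $y_0$ of $y$. Translating by $\beta_0^\vee(F_S^*)$, choose $\Theta'$ spherical outside $S$ with $f'_S(y_0,\cdot)\ne0$. Then choose a compactly supported smooth function $j$ such that $c(y)=\int j(\bx)f'_S(y,\bx)d\bx$ does not vanish on that neighborhood.

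By (\ref{Heq}), a Schwartz function $\phi$ on $H(F_S)$ acts for each $y$ as an integral operator. Its kernel is obtained from $\phi$ by a partial Fourier transform and a linear substitution depending on $y$. Hence any Schwartz kernel whose support in $y$ is a compact subset of $F_S^*$ arises in this way, from a function $\phi$ whose integrals over the cosets of $Z(F_S)$ vanish. Take the kernel $f(y,\bx)j(\bx')/c(y)$. Then $\Theta=\phi*\Theta'$ has both required properties.
\ed

\subsection{Comparison with Poincar\'e series}

Let $\varphi_S$ be a smooth function on $\SL_2(F_S)$ with $\varphi_S(n(u)g)=\psi(\kappa u)\varphi_S(g)$. We assume that its support is compact modulo $\{n(u)\}$ and is contained in the big Bruhat cell at each place of $S$. For $v\notin S$ let $\varphi_v(n(u)k)=\psi(\kappa u)$ for $k\in\SL_2(\OO_v)$, and let $\varphi_v$ vanish at all other elements. Put $\varphi=\varphi_S\prod\varphi_v$ and
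$$\mathcal P(g)=\sum_{\gamma\in\{n(u)\}\backslash\SL_2(F)}\varphi(\gamma g).$$
This is a smooth compactly supported function on $\SL_2(F)\backslash\SL_2(\A)$. Put
$$O(\varphi;y,a)=\int\varphi(m(y^{-1})Jn(u))\,\psi(-au)\,du.$$
Only the big cell contributes to $\mathcal P^a(g)$ for $g\in\SL_2(\A^S)$, so $\mathcal P^a(g)=\sum_{y\in F^*}O(g\varphi;y,a)$. For $v\notin S$ the usual calculation gives
\begin{equation}\label{orbeq}
O(m(t)\varphi_v;y,a)=|t|^2\Kl(\kappa t^2a;\,ty).
\end{equation}
Fix $\chi_0\in C_c^\infty(L_S^*)$ equal to $1$ near $1$. Let $\theta$ be the function given by Proposition \ref{thetaprop} for
$$\Phi(y,\xi)=\chi_0(\xi)\,|y|^{\frac12}\,O(\varphi_S;y,\Nm\xi).$$

By a {\it selection} we mean a set $\Sigma$ of places of $L$ that consists of one place of degree one above each $v\notin S$ having such a place. For $w\in\Sigma$ we identify $L_w$ with $F_v$. The spherical Hecke algebra of $\SL_2(F_v)$ is generated by one self-adjoint operator $T_w$. Its eigenvalue on an unramified representation of $\GL_2(F_v)$ determines the adjoint lift, and is determined by it. The algebra $\HH_\Sigma$ generated by all $T_w$, $w\in\Sigma$, acts on spherical functions over both $F$ and $L$. A pair $(\xi,t)$ will be called {\it $\Sigma$-admissible} if $\xi\in L^*$ is a unit outside $S\cup\Sigma$ and $t$ is an idele with components only in $\Sigma$.

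\begin{prop}\label{idprop}
For every selection $\Sigma$, every $\Sigma$-admissible pair $(\xi,t)$ and every $h\in\HH_\Sigma$ one has
$$(h\theta)^\xi(m(t))=\chi_0(\xi)\,(h\mathcal P)^{\Nm\xi}(m(t)).$$
\end{prop}

\Pf. For $h=1$ the two sums over $y$ agree term by term, by Theorem \ref{sphthm}, formula (\ref{orbeq}) and the product formula for $|y|^{1/2}$. The value at $m(t)$ of $T_w$ applied to a spherical Whittaker function is a linear combination of its values at $m(t\varpi_w^j)$, $j=0,\pm1$. The coefficients depend only on the valuation of $\xi_wt_w^2$. Since $\xi_w$ and $\Nm\xi$ have the same valuation, the identity is preserved by each $T_w$.
\ed

For a unitary cuspidal representation $\tau$ of $\GL_2$, over $F$ or $L$, consider the closed span of the restrictions of its forms to $\SL_2$. Let $\VV_\tau$ be the subspace of vectors that are spherical outside $S$. It depends only on the twist class of $\tau$, and these spaces span the cuspidal functions spherical outside $S$ (see \cite{LL}). Each $\VV_\tau$ consists of joint eigenvectors of $\HH_\Sigma$. If $\tau$ is unramified outside $S$, then $\VV_\tau$ is a quotient of $\tau_S$, which is a finite sum of irreducible representations of $\SL_2$. In this case every smooth vector of $\VV_\tau$ is the restriction of a form in $\tau$ that is spherical outside $S$. We write $\pr_\tau$ for the orthogonal projection to $\VV_\tau$.

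\begin{lem}\label{nonvanlem}
One can choose $\varphi_S$ so that $(\pr_\pi\mathcal P)^1(1)\ne0$.
\end{lem}

\Pf. View the functionals $\ell_a:u\mapsto u^a(1)$ as distribution vectors of $\VV_\pi$. We have $\ell_1\ne0$. Since $\kappa$ is the square of an $S$-unit, $\ell_\kappa$ is a translate of $\ell_1$ by a diagonal matrix. Take $\varphi_S(g)=\int\phi(n(u)g)\psi(-\kappa u)du$, with $\phi$ smooth and compactly supported in the big cell. By unfolding, $(\pr_\pi\mathcal P)^1(1)$ is a fixed non-zero multiple of the value on $\phi$ of the distribution $\langle g^{-1}\ell_\kappa,\ell_1\rangle$.

Suppose that this distribution vanishes on the big cell. Then so does $\langle g^{-1}\ell_1,\ell_1\rangle$, and so does $\langle g^{-1}u,u\rangle$ for $u=b*\ell_1$, where $b$ is any smooth compactly supported function on the Borel subgroup. The norm on $\pi_S$ is the $L^2$-norm in the Kirillov model. Hence $b*\ell_1$ is a bounded functional, that is, $u\in\VV_\pi$. It is non-zero for suitable $b$. But then $\langle g^{-1}u,u\rangle$ is continuous and non-zero at $1$, and the big cell is dense. This is a contradiction.
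\ed

We fix such a function $\varphi_S$, together with the corresponding $\Theta$ and $\theta$.

\subsection{The constant term}

\begin{lem}\label{constlem}
There is a finite-dimensional translation invariant space $D$ of functions on $\A^*/F^*$ with the following property. For every $\Theta\in\RR$ and $g\in G(\A)$, the function $m\mapsto\Theta_H(mg)$ on $M(\A)$ lies in $D\circ\omega$. Here $\Theta_H$ is the constant term along $H$.
\end{lem}

\Pf. Suppose that $\Theta_H$ has a non-zero Fourier coefficient for a non-trivial character of the root group of $\alpha$. Let $U$ be generated by all positive root groups except that of $\beta_0$. Then $\Theta$ has a non-zero coefficient along $U$ for a character supported on $\alpha$. The reflection in $\beta_0$ normalizes $U$ and takes this character to one supported on $\alpha+\beta_0$. Restrict to $U\cap H$ and expand along the root group of $\beta_0$. We obtain a non-zero coefficient along $H$ for a vector $\ba'=(0,0,b,b_0)$ with $b\ne0$. As $E$ is a field, all three conjugates of $b$ are non-zero. So $\ba'$ is not a pure tensor, contrary to (R2) at a split place.

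Thus $\Theta_H$ is left invariant under the adelic root group of $\alpha$ and under $M(F)$, hence under $M_1(\A)$. For a form that is finite under a maximal compact subgroup, the functions $\Theta_H(mg)$ are therefore automorphic forms on $\A^*/F^*$, and they span a finite-dimensional space $D$. The same $D$ works for all translates of this form and their limits. These exhaust $\RR$, which is irreducible.
\ed

\begin{lem}\label{L2lem}
There are a finite set $\Sigma_0$ of places of $L$, lying above distinct split places outside $S$, and a polynomial $h_0$ in the $T_w$, $w\in\Sigma_0$, with the following properties: $h_0$ acts on $\VV_\pi$ by a non-zero scalar, and $h_0\theta$ is square integrable together with all its derivatives.
\end{lem}

\Pf. By Lemmas \ref{iotalem} and \ref{constlem}, $\Theta_H\circ\iota$ is left invariant under $n(\A_L)$, and it is a finite sum of generalized eigenfunctions for left translations by $m(t)$. The eigencharacters have the form $|\Nm t|\,\mu_j(\Nm t)$, where the $\mu_j$ are Hecke quasi-characters of $F$. At a place $w$ of degree one, the $j$-th summand is killed by a power of $T_w-c_{j,w}$. Here $c_{j,w}$ is the eigenvalue corresponding to the adjoint lift $\mu_{j,v}\boxplus1\boxplus\mu_{j,v}^{-1}$. By Lemma \ref{multlem}(a), this lift differs from $\Ad(\pi_v)$ at infinitely many split places. Choose such places, distinct for distinct $j$, and a place $w_j$ above each. Let $h_0$ be a large power of $\prod_j(T_{w_j}-c_{j,w_j})$.

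Then $h_0\theta$ is the restriction of a form in $\RR$ whose constant term along $H$ vanishes on the image of $\iota$. A Siegel set for $\SL_2(\A_L)$ consists of elements $m(t)c$, with $t\ge1$ real and $c$ in a compact set. We have $\iota(m(t))=\omega^\vee(t^2)$, and along this ray an automorphic form differs from its constant term along $H$ by a rapidly decreasing function \cite[I.2]{MW}. So $h_0\theta$ is rapidly decreasing, and the same argument applies to its derivatives.
\ed

\section{Proof of the main theorem}\label{proofsec}

\subsection{Adjoint parameters}

For an unramified representation $\tau$ of $\GL_2(F_v)$, let $W_\tau$ be its spherical Whittaker function with $W_\tau(1)=1$.

\begin{prop}\label{adprop}
(i) For every place $w|v$ of degree one with $v\notin S$, one has $\Ad(\Pi_w)\simeq\Ad(\pi_v)$.

\noindent(ii) There are continuous functions $\WW$ on $L_S^*$ and $\WW'$ on $F_S^*$, with $\WW'(1)\ne0$, such that for every selection $\Sigma\supset\Sigma_0$ and every $\Sigma$-admissible pair $(\xi,t)$ one has
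$$\WW(\xi)\prod_{w\in\Sigma}W_{\Pi_w}(g_w)=\chi_0(\xi)\,\WW'(\Nm\xi)\prod_{w\in\Sigma}W_{\pi_v}(g_w),$$
where $g_w=\diag(\xi_wt_w,t_w^{-1})$.
\end{prop}

\Pf. A given pair $(\xi,t)$ involves finitely many places of $\Sigma$, so we are free to change $\Sigma$ above the other split places. There are countably many twist classes of cuspidal representations $\tau$ over $L$. By Lemma \ref{multlem}(b), each class other than that of $\Pi$ has $\Ad(\tau_w)\not\simeq\Ad(\pi_v)$ at infinitely many $w$ above split places. Go through these classes in turn, and for each put one such $w$ into $\Sigma$, always above a new $v$. We may thus assume that only twists of $\Pi$ can have the same adjoint parameters as $\pi$ on all of $\Sigma$.

The spectrum of $T_w$ on either $L^2$-space lies in a bounded interval. Let $\mathcal X$ be the product of these intervals over $w\in\Sigma$, and let $x\in\mathcal X$ be the system of eigenvalues of $\pi$. Since $\mathcal X$ is compact and metrizable, there are $h_n\in\HH_\Sigma$ that are uniformly bounded on $\mathcal X$ and converge pointwise to the characteristic function of $x$. By the spectral theorem, $h_n$ converges strongly to the projection $E_x$ onto the joint eigenspace. It commutes with derivatives. So by Sobolev's inequality the convergence is locally uniform on the functions $h_0\theta$ and $h_0\mathcal P$. Proposition \ref{idprop} gives in the limit
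\begin{equation}\label{limeq}
(E_xh_0\theta)^\xi(m(t))=\chi_0(\xi)\,(E_xh_0\mathcal P)^{\Nm\xi}(m(t)).
\end{equation}

The continuous spectrum contains no eigenvectors of $T_w$, because the eigenvalue is a non-constant analytic function along each family of Eisenstein series. The constant function does not have eigenvalues $x$. Hence both eigenspaces are cuspidal. Over $F$, Lemma \ref{multlem}(b) gives $E_x=\pr_\pi$. Over $L$, by the choice of $\Sigma$, either $E_x=\pr_\Pi$ or $E_x=0$, according as $\Ad(\Pi_w)\simeq\Ad(\pi_v)$ holds for all $w\in\Sigma$ or not.

For $\xi=1$ and $t=1$ the right-hand side of (\ref{limeq}) is non-zero, by Lemmas \ref{nonvanlem} and \ref{L2lem}. So $E_x=\pr_\Pi$. Every selection contains the places of degree one whose Frobenius is a $3$-cycle, and at split places we have (\ref{Pieq}). This proves (i).

The functions $\pr_\Pi h_0\theta$ and $\pr_\pi h_0\mathcal P$ do not depend on $\Sigma$. They are restrictions of forms in $\Pi$ and $\pi$ that are spherical outside $S$. Let $\WW$ and $\WW'$ be the $S$-parts of the Whittaker functions of these forms, restricted to the matrices $\diag(*,1)$. Then (\ref{limeq}) is the identity in (ii).
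\ed

\subsection{The sign}

Adjoint parameters and central characters determine a Satake parameter only up to sign. We remove this ambiguity by varying $\xi$.

\begin{prop}\label{signprop}
For every place $w|v$ of degree one with $v\notin S$, one has $\Pi_w\simeq\pi_v$.
\end{prop}

\Pf. Suppose that this fails at $w_0|v_0$. Then $w_0$ is inert in $\wt L$. By Proposition \ref{adprop}(i) and (\ref{Pieq}), the two Satake parameters differ by the factor $-1$, and their traces are non-zero. Let $\mathfrak P_0$ be the prime of $\wt L$ above $w_0$. Fix a prime $\mathfrak P_1$ of $\wt L$ above a split place $v_1\notin S$ that does not lie below $\Sigma_0$. Let $C$ be the quotient of the idele class group of $\wt L$ by the local units outside $S$ and by the square of a uniformizer at $\mathfrak P_1$. This group is compact.

For a prime $\mathfrak P$ of $\wt L$ outside $S$, let $a(\mathfrak P)$ be the trace of the Satake parameter of $\pi_{\wt L}$, and let $q_{\mathfrak P}$ be the order of the residue field. Since $\pi_{\wt L}$ is not dihedral, it has no self-twist. So for a character $\mu$ of $C$, the function $L^S(s,\pi_{\wt L}\times\pi_{\wt L}^\vee\otimes\mu)$ has a simple pole at $s=1$ if $\mu=1$, and is finite and non-zero there otherwise \cite{JS}, \cite{Sh}. By (B5), prime powers and primes of degree at least $2$ over $F$ make a bounded contribution to its logarithm as $s\to1$. Therefore the measures
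$$\Big(\log\frac1{s-1}\Big)^{-1}\sum_{\mathfrak P\text{ above split places}}|a(\mathfrak P)|^2\,q_{\mathfrak P}^{-s}\,[\mathfrak P]$$
on $C$ converge to the Haar measure as $s\to1^+$. Hence every neighborhood of the class of $\mathfrak P_0$ contains infinitely many primes $\mathfrak P$ above split places with $a(\mathfrak P)\ne0$.

This means that there are elements of $\wt L^*$, arbitrarily close to $1$ in $\wt L_S^*$, whose divisor outside $S$ is $\mathfrak P_0-\mathfrak P+2r\mathfrak P_1$ for such a prime $\mathfrak P$ and some $r\in\Z$. We may require $\mathfrak P$ to lie above a place of $F$ different from $v_1$ and from those below $\Sigma_0$. Taking norms, we get $\xi\in L^*$, arbitrarily close to $1$ in $L_S^*$, with divisor $3w_0-w+2rw_1$ outside $S$.

Choose a selection containing $\Sigma_0$, $w$ and $w_1$. Choose $t$ so that $\xi t^2$ has valuation $1$ at $w_0$ and $w$, and valuation $0$ at the other places of $\Sigma$. The local Whittaker values in Proposition \ref{adprop}(ii) are then non-zero. They are the same on the two sides except at $w_0$, where they differ by the factor $-1$. So $\WW(\xi)=-\WW'(\Nm\xi)$. Letting $\xi$ tend to $1$, we get $\WW(1)=-\WW'(1)$. On the other hand, the pair $(1,1)$ gives $\WW(1)=\WW'(1)\ne0$. This is a contradiction.
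\ed

Thus $\Pi$ has the required component at every place outside $S$.

\subsection{Places in $S$}

Let $w|v$ with $v\in S$. Denote by $\sigma$ the parameter of $\Pi_w$, by $\sigma_v$ that of $\pi_v$, and by $\sigma'$ the restriction of $\sigma_v$ to $L_w$. By (\ref{Pieq}) we may assume that $w$ does not split in $\wt L$. Then $v$ is finite, its decomposition group is $\Z/3$ or $A_4$, and all other places of $L$ above $v$ split in $\wt L$. Let $\eta$ be a non-trivial character of the cubic extension $\wt L_w/L_w$.

The parameters $\sigma$ and $\sigma'$ have the same determinant and the same restriction to $\wt L_w$. If $\sigma'$ is indecomposable, it remains so over $\wt L_w$. Then $\sigma=\sigma'\otimes\eta^j$, and the determinant gives $\eta^j=1$. So we may assume that
\begin{equation}\label{pseq}
\sigma'=\mu_1\oplus\mu_2,\qquad\sigma=\mu_1\eta^j\oplus\mu_2\eta^{-j}.
\end{equation}

We have $\Ind_L^F1=1\oplus\Ind_E^F\eta_2$, where $\eta_2$ is the character of $E(\sqrt\delta)/E$. Hence for every Hecke character $\mu$ of $F$,
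\begin{align*}
L^S(s,\Pi\otimes\mu_L)&=L^S(s,\pi\otimes\mu)\,L^S(s,\pi_E\otimes\eta_2\mu_E),\\
L^S(s,\Pi\times\Pi^\vee\otimes\mu_L)&=L^S(s,\pi\times\pi^\vee\otimes\mu)\,L^S(s,\pi_E\times\pi_E^\vee\otimes\eta_2\mu_E).
\end{align*}
Compare the functional equations, taking $\mu$ highly ramified at the finite places of $S$ other than $v$. At those places the $\gamma$-factors depend only on determinants \cite{De}, so they cancel. The archimedean factors, and those at the other places above $v$, are already known to agree. We find that $\sigma\otimes\mu$ and $\sigma'\otimes\mu$ have the same $\gamma$-factor for every character $\mu$ of $F_v^*$. The same holds for $\sigma\otimes\sigma^\vee$ and $\sigma'\otimes\sigma'^\vee$. By (B5), the poles of $L(s,\cdot)$ and $L(1-s,\cdot^\vee)$ cannot cancel in these $\gamma$-factors. So the $L$-factors agree as well.

If $\sigma_v$ is decomposable, then $\mu_1$ comes from $F_v$. Twisting by its inverse, we see that $\mu_1$ occurs in $\sigma$, and so $\sigma\simeq\sigma'$.

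Otherwise $\sigma_v$ is irreducible and the decomposition group is $A_4$. The restriction of $\sigma_v$ to $\wt L_w$ is reducible. It must be scalar, since $A_4$ has no subgroup of index $2$. Hence $\sigma_v$ has projective image $A_4$, and $\mu_1/\mu_2=\eta^{\pm1}$. By (\ref{pseq}), $\sigma$ is either isomorphic to $\sigma'$ or scalar. In the second case $L(s,\sigma\otimes\sigma^\vee)$ would have a pole of order $4$ at $s=0$, whereas $L(s,\sigma'\otimes\sigma'^\vee)$ has a pole of order $2$. Therefore $\sigma\simeq\sigma'$. The proof of Theorem \ref{mainthm} is complete.
\ed

\section{Automorphic induction and base change for $\GL_3$}\label{indsec}

In this section $L/F$ is an arbitrary extension of number fields of degree $4$. We use the following converse theorem \cite{CPS}. Let $n\ge3$, and let $\Xi$ be an irreducible admissible representation of $\GL_n(\A)$ whose central character is automorphic and whose $L$-function converges in a half-plane. Suppose that for all cuspidal $\tau$ on $\GL_r$ with $r\le n-2$, the functions $L(s,\Xi\times\tau)$ and $L(s,\Xi^\vee\times\tau^\vee)$ are entire, bounded in vertical strips, and related by the standard functional equation. Then $\Xi$ is cuspidal automorphic. Recall also that the local Langlands correspondence preserves the factors of pairs, and that global $L$- and $\varepsilon$-factors are unchanged by induction \cite{De}.

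\subsection{Induction of characters}

\begin{thm}\label{indthm}
Let $\chi$ be a Hecke character of $L$, and put $\sigma=\Ind_{W_L}^{W_F}\chi$. Then there is an isobaric automorphic representation $I(\chi)$ of $\GL_4(\A_F)$ whose parameter at every place $v$ is $\sigma_v$. It is cuspidal if $\sigma$ is irreducible.
\end{thm}

\Pf. We may assume that $\chi$ is unitary. The image of $\sigma$ is solvable. So if all constituents of $\sigma$ have dimension at most $2$, we can apply (B3). If there is a constituent of dimension $3$, the other one is a character $\mu$, and $\chi=\mu\circ\Nm_{L/F}$. The first constituent is then a twist of a three-dimensional representation of $A_4$ or $S_4$. Such a representation is monomial, so (B2) applies.

Now let $\sigma$ be irreducible, and let $\Xi$ be the admissible representation with parameters $\sigma_v$. For cuspidal $\tau$ on $\GL_1$ or $\GL_2$, Theorem \ref{mainthm} gives
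$$L(s,\Xi\times\tau)=L(s,\tau_L\otimes\chi),$$
and likewise for the duals and the $\varepsilon$-factors. The right-hand side has all the required properties unless $\tau_L\otimes\chi$ has a constituent of the form $|\cdot|^z$. In that case $\tau$ is a character or is of solvable type, so it corresponds to a representation of $W_F$. By Frobenius reciprocity, a twist of its dual occurs in $\sigma$, which is impossible. Hence $\Xi$ is cuspidal automorphic.
\ed

\begin{cor}
Every monomial four-dimensional Artin representation over a number field is automorphic. So is every irreducible imprimitive four-dimensional Artin representation with solvable image.
\end{cor}

\Pf. The first statement is the case of Theorem \ref{indthm} in which $\chi$ has finite order. An imprimitive representation of dimension $4$ is either monomial or induced from a two-dimensional representation over a quadratic extension. The latter case follows from (B3) and (B1).
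\ed

\subsection{The case of $\GL_3$}

\begin{thm}\label{gl3thm}
Every cuspidal representation $\tau$ of $\GL_3(\A_F)$ has a base change to $L$.
\end{thm}

\Pf. Let $\Xi$ be the admissible representation of $\GL_3(\A_L)$ obtained by restricting the local parameters of $\tau$. For every Hecke character $\chi$ of $L$, Theorem \ref{indthm} gives
$$L(s,\Xi\otimes\chi)=L(s,\tau\times I(\chi)),$$
and likewise for the duals and the $\varepsilon$-factors. By the theory of Rankin--Selberg convolutions (see \cite{JS}, \cite{Sh}, \cite{GSh}), the hypotheses of the converse theorem hold unless some $I(\chi)$ has a twist of $\tau^\vee$ as a constituent. In that case the proof of Theorem \ref{indthm} shows that $\tau$ corresponds to a twist of a three-dimensional representation of $\Gal(\wt L/F)$. Its restriction to $\Gal(\wt L/L)\subset S_3$ is a sum of representations of dimension at most $2$, and we conclude by (B3).
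\ed

\end{document}
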